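# Adding a handle: a stable congruence subgroup theorem and a profinite Dehn–Nielsen–Baer theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the kernel and the image of the action of the profinite mapping class group on the profinite surface group. In every genus, the congruence kernel becomes central after one handle is added. It follows that the finite simple quotients given by SO(3) quantum representations are congruence quotients. A parallel argument, combined with theorems of Boggi and Boggi–Funar, determines the automorphism groups of profinite pure surface braid groups on at least four strands. Apart from permutations of the strands, there are only the procongruence mapping class group and the Grothendieck–Teichmüller group.

## 1. Introduction

Let $S=S_{g,r}$ be an oriented surface of genus $g$ with $r$ punctures and $\chi(S)<0$. Write $\Gamma(S)$ and $P\Gamma(S)$ for its mapping class group and pure mapping class group. A superscript $\pm$ allows reversal of orientation, and a hat denotes profinite completion. Consider the universal monodromy representation
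$$\widehat\Gamma(S)\longrightarrow \operatorname{Out}(\widehat\pi_1(S)).$$
Its kernel is the *congruence kernel* $K(S)$. Its image is the *procongruence mapping class group* $\check\Gamma(S)$. A finite quotient of $\Gamma(S)$ is a *congruence quotient* if it factors through $\check\Gamma(S)$.

### The kernel

Ivanov's congruence subgroup problem asks whether $K(S)=1$. This is known in genus 0 [DDH], genus 1 [As] and genus 2 [B1], and is open for $g\ge3$. Wilton [Wi] showed that it would follow from residual finiteness of hyperbolic groups. Klukowski [Kl] treated special families of subgroups.

For a subsurface $\Sigma\subset S$, let $\Gamma[\Sigma]\subset P\Gamma(S)$ be the group of pure classes supported in $\Sigma$. Let $M[\Sigma]$ be its closure in the full profinite completion $\widehat\Gamma(S)$.

**Theorem A.** *Let $g\geq 2$ and let $\alpha\subset S$ be a nonseparating curve. Then $K(S)\cap M[S\setminus\alpha]$ is independent of $\alpha$ and is central in $\widehat{P\Gamma}(S)$.*

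By compactness, the theorem has the following finite form. For every finite quotient $Q$ of $P\Gamma(S)$, there is a congruence subgroup $\Lambda$ such that every element of $\Lambda$ supported off a nonseparating curve maps into the centre of $Q$. Note that every connected subsurface of smaller genus misses a nonseparating curve.

Write $\Gamma_g=\Gamma(S_{g,0})$, and let $\Gamma_g^1\subset\Gamma_{g+1}$ be the group of a genus $g$ subsurface with one boundary component. Call a finite quotient $\Gamma_g\to Q$ *extendable* if some finite index subgroup of $\Gamma_{g+1}$ meets $\Gamma_g^1$ inside the kernel of $\Gamma_g^1\to\Gamma_g\to Q$.

**Corollary 1.** *Let $g\ge2$.*

1. *A finite quotient of $\Gamma_g$ with trivial centre is a congruence quotient if and only if it is extendable.*
2. *If $\widehat{\Gamma_g^1}\to\widehat\Gamma_{g+1}$ is injective, then $K(S_{g,0})$ is central. If in addition $\widehat\Gamma_{g+1}$ has trivial centre, then $K(S_{g,0})=1$.*
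3. *Let $g\ge3$, let $p\ge5$ be prime, and let $J\subset\mathbb Z[\zeta_p]$ be a maximal ideal not containing $p$. The reduction $\rho_{J,g}$ modulo $J$ of the projective SO(3) quantum representation of $\Gamma_g$ is a congruence quotient.*

Part 3 answers a question of Detcherry, Godfard and Santharoubane [DGS, §9].

### The image

The Dehn–Nielsen–Baer theorem describes $\Gamma(S)$ as a group of outer automorphisms of $\pi_1(S)$. The group $\operatorname{Out}(\widehat\pi_1(S))$ is too large for a literal profinite analogue, and Grothendieck–Teichmüller theory uses configuration spaces instead.

Let $\Pi_n=\Pi_n(S)$ be the profinite completion of the pure braid group of $S$ on $n$ strands. Let $\operatorname{Out}^F(\Pi_n)$ be the group of outer automorphisms preserving the kernel of each map that forgets strands. Write $\widehat{GT}$ for the Grothendieck–Teichmüller group and $\Sigma_n$ for the symmetric group. The best previous results are the following.

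- For $S=S_{0,3}$ and $n\ge2$, one has $\operatorname{Out}(\Pi_n)=\widehat{GT}\times\Sigma_{n+3}$. This is due to Hoshi, Minamide and Mochizuki [HMM], building on Harbater and Schneps [HS]. Minamide and Nakamura [MN] treated Artin braid groups and $\widehat{P\Gamma}(S_{1,2})$.
- For any $S$ and $n\ge4$, Hoshi and Mochizuki [HM2] constructed a surjection $T:\operatorname{Out}^F(\Pi_n)\to\widehat{GT}$, the *tripod homomorphism*. Its kernel contains $\check\Gamma(S)$. To my knowledge, this kernel had not been determined in positive genus.
- Boggi and Funar [BF2] and Boggi [B3] determined the automorphisms of $\check\Gamma^\pm(S)$ and $\check\Gamma(S)$ that are *assumed* to preserve Dehn twists. Boggi [B3] calls the removal of this inertia condition in positive genus a major open problem. Related results are in [Lo] and [LNS].

**Theorem B.** *For $g\ge1$ and $n\ge4$, the sequence*
$$1\longrightarrow\check\Gamma(S)\longrightarrow\operatorname{Out}^F(\Pi_n(S))\overset{T}{\longrightarrow}\widehat{GT}\longrightarrow1$$
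*is exact. If $(g,r)\ne(1,1)$, then $\check\Gamma(S)$ is normal in $\operatorname{Out}(\Pi_n(S))$, with quotient $\widehat{GT}\times\Sigma_n$.*

Thus $\check\Gamma(S)$, which is defined as a closure, has an intrinsic description in terms of the profinite braid group.

**Corollary 2.** *Let $g\ge2$ and $n\ge4$. Regard $\Pi_n=\Pi_n(S_{g,0})$ as the kernel of $P\check\Gamma(S_{g,n})\to\check\Gamma_g$.*

1. *The outer automorphisms of $P\check\Gamma(S_{g,n})$ that preserve $\Pi_n$ form the group $\widehat{GT}\times\Sigma_n$.*
2. *Every automorphism of $P\check\Gamma^\pm(S_{g,n})$ that preserves $\Pi_n$ is conjugation by an element of $\check\Gamma^\pm(S_{g,n})$.*
3. *In genus 2, with no condition on the automorphisms, $\operatorname{Out}(\widehat{P\Gamma}(S_{2,n}))\cong\widehat{GT}\times\Sigma_n$.*

### Method, dependence and limits

Both theorems come from one observation. Once a handle is attached, the whole mapping class group is generated by pushing the feet of that handle, and such pushes are controlled by the old surface. Putman and Wieland [PW] used pushing subgroups to compare genus $g$ with genus $g+1$ in their work on virtual Betti numbers. The use of point pushing in the congruence problem goes back to [DDH] and [As]. The conclusions resemble the centrality of $K_2$ and the normality of the elementary subgroup in algebraic K-theory.

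Theorem A and the stable form of Theorem B (Theorem 4.3) use only the standard facts in §2. To remove the added handles and reach Theorem B, I use three results of [B2], [BF1] and [BF2], stated as (P1)–(P3) in §5. I take them as stated and have not checked their proofs. They are strong results and carry the whole weight of that step, so Theorem B and Corollary 2 depend on them essentially.

I do not prove that $K(S)=1$. Nor do I prove that $\Pi_n$ is characteristic in $P\check\Gamma(S_{g,n})$ when $g\ge3$.

## 2. Preliminaries

Homomorphisms of profinite groups are continuous. We write $\tau_\gamma$ for the Dehn twist about $\gamma$. We use three standard facts.

**(S1)** Let $\Sigma$ be a component of the complement of a multicurve in $S$. Then $\widehat\pi_1(\Sigma)$ embeds in $\widehat\pi_1(S)$ and is its own normalizer. A peripheral loop generates a copy of $\widehat{\mathbb Z}$, which is its own normalizer [Mo, §1]. The group $\widehat\pi_1(S)$ has trivial centre, so the Birman and Fadell–Neuwirth sequences remain exact after profinite completion.

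In particular, an outer automorphism of $\widehat\pi_1(S)$ that preserves the conjugacy class of $\widehat\pi_1(\Sigma)$ restricts to a well-defined outer automorphism of $\widehat\pi_1(\Sigma)$. This restriction is continuous.

**(S2)** Point pushing gives an exact sequence ([As], [B1, Theorem 2.4])
$$1\to\widehat\pi_1(S_{g,r})\to P\check\Gamma(S_{g,r+1})\to P\check\Gamma(S_{g,r})\to1 .$$

**(S3)** Call two curves *adjacent* if they meet transversally in exactly one point. For $g\ge2$, any two nonseparating curves are joined by a chain of adjacent curves, and the twists about nonseparating curves generate $P\Gamma(S)$ [FM, Chapter 4].

Let $g\ge2$, and let $\alpha$ be a nonseparating curve with a chosen side. The surface $S\setminus\alpha$ has two new punctures $\alpha_+$ and $\alpha_-$, with $\alpha_+$ on the chosen side. The surjection $\Gamma[S\setminus\alpha]\to P\Gamma(S\setminus\alpha)$ has kernel $\langle\tau_\alpha\rangle$. Define $B_\alpha$ to be the preimage of the group of pushes of $\alpha_+$.

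**Lemma 2.1.** *Let $\beta$ be adjacent to $\alpha$. Let $R$ be the complement of a regular neighbourhood of $\alpha\cup\beta$, and let $c=\partial R$.*

1. *$B_\alpha/\langle\tau_\alpha\rangle\cong\pi_1(R)$, and $\tau_c\in B_\alpha$.*
2. *$\Gamma[S\setminus\alpha]=B_\alpha\cdot\Gamma[R]$.*
3. *$B_\alpha$ acts transitively on the curves adjacent to $\alpha$.*

*Proof.* In $S\setminus\alpha$, the curve $c$ bounds a disc whose punctures are $\alpha_+$ and $\alpha_-$. So $\tau_c$ is a push of $\alpha_+$ around $\alpha_-$, and filling in $\alpha_+$ gives a surface that retracts to $R$. Parts 1 and 2 now follow from the Birman sequence.

By change of coordinates, $\Gamma[S\setminus\alpha]$ is transitive on the curves adjacent to $\alpha$. Since $\Gamma[R]$ fixes $\beta$, part 3 follows from part 2. ∎

## 3. The congruence kernel

### Proof of Theorem A

Write $K=K(S)$ and keep the notation of Lemma 2.1. Let $\overline B_\alpha$ be the closure of $B_\alpha$ in $\widehat\Gamma(S)$.

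*Step 1: $K\cap\overline B_\alpha=1$.*

Let $k$ lie in this intersection, and lift it to the profinite completion of $B_\alpha$. By (S1), $k$ induces the trivial outer automorphism of $\widehat\pi_1(S\setminus\alpha)$. By (S2), the point-pushing map
$$\widehat\pi_1(R)\to\operatorname{Out}(\widehat\pi_1(S\setminus\alpha))$$
is injective. Hence the lift has trivial image in $\widehat\pi_1(R)$, and $k=\tau_\alpha^s$ for some $s\in\widehat{\mathbb Z}$. The action on $H_1(S,\widehat{\mathbb Z})$ gives $s=0$.

*Step 2: $K\cap M[S\setminus\alpha]=K\cap M[R]$.*

Let $k\in K\cap M[S\setminus\alpha]$. By Lemma 2.1 and compactness, $k=bm$ with $b\in\overline B_\alpha$ and $m\in M[R]$.

Filling in $\alpha_+$ gives a retraction $\widehat\pi_1(S\setminus\alpha)\to\widehat\pi_1(R)$. Both $k$ and $b$ induce the trivial outer automorphism of this quotient. Therefore $m$ does too.

Lift $m$ to the profinite completion of the mapping class group of $R$ relative to $c$, and choose a base point on $c$. The lift acts on $\widehat\pi_1(R)$ by an inner automorphism that fixes the loop $c$. By (S1), this is conjugation by a power of $c$. So it agrees with the action of $\tau_c^s$ for some $s\in\widehat{\mathbb Z}$.

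Put $m'=\tau_c^{-s}m\in M[R]$. This element acts trivially on the profinite fundamental groups of both sides of $c$, so $m'\in K$. Then
$$k\,m'^{-1}=b\,\tau_c^s\in K\cap\overline B_\alpha=1 .$$
Thus $k=m'\in M[R]$. The reverse inclusion is clear.

*Step 3: conclusion.*

The subsurface $R$ is symmetric in $\alpha$ and $\beta$. So Step 2 gives
$$K\cap M[S\setminus\alpha]=K\cap M[S\setminus\beta]$$
whenever $\alpha$ and $\beta$ are adjacent. By (S3), this is one and the same group $Z$ for all nonseparating curves.

The twist $\tau_\alpha$ centralizes $M[S\setminus\alpha]$. Hence $Z$ commutes with every nonseparating twist, and by (S3) it is central in $\widehat{P\Gamma}(S)$. ∎

### Proof of Corollary 1

Let $R\subset S_{g+1,0}$ be the subsurface defining $\Gamma_g^1$. A quotient $Q$ is extendable exactly when $\widehat{\Gamma_g^1}\to Q$ factors through $M[R]$.

Let $k\in K(S_{g,0})$. By (S2), any lift of $k$ to $\widehat\Gamma(S_{g,1})$ can be corrected by a profinite point push so that it lies in $K(S_{g,1})$. Lift it further to $\widehat{\Gamma_g^1}$, and correct by a power of the boundary twist as in Step 2. The resulting lift $\tilde k$ acts trivially on $\widehat\pi_1(R)$. Its image in $\widehat\Gamma_{g+1}$ therefore lies in $K(S_{g+1,0})\cap M[R]$, which is central by Theorem A.

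This proves part 2. It also shows that $K(S_{g,0})$ maps into the centre of every extendable quotient, which gives one direction of part 1.

Conversely, an element of the kernel of $\widehat{\Gamma_g^1}\to\widehat\Gamma_{g+1}$ acts by an inner automorphism on $\widehat\pi_1(S_{g+1,0})$. It then does so on the quotient $\widehat\pi_1(S_{g,0})$ obtained by collapsing the added handle. So it dies in every congruence quotient of $\Gamma_g$, and these quotients are all extendable.

For part 3, we use the factorization rule for quantum representations (see [DGS, §2]). After inverting $p$, it gives a $\Gamma_g^1$-equivariant decomposition
$$\mathcal V(S_{g+1,0})=\bigoplus_\mu \mathcal V(R,\mu)\otimes \mathcal V(S_{g+1,0}\setminus R,\mu).$$
The summand $\mu=0$ is $\mathcal V(S_{g,0})\otimes \mathcal V(S_{1,0})$. So an element of $\Gamma_g^1$ that acts by a scalar modulo $J$ in genus $g+1$ also does so in genus $g$. Thus $\rho_{J,g}$ is extendable. Its image is a nonabelian finite simple group by the surjectivity theorem of [DGS], and part 1 applies. ∎

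## 4. A stable Dehn–Nielsen–Baer theorem

Let $X$ be a hyperbolic surface with a puncture $t$. Call the two moving points of $\Pi_2(X)$ $x$ and $y$. The kernels of forgetting $x$ and of forgetting $y$ are, respectively,
$$F_x=\widehat\pi_1(X\setminus y,\,x),\qquad F_y=\widehat\pi_1(X\setminus x,\,y).$$

Choose a closed disc $D$ with $t$ and $y$ in its interior, with no other puncture, and with $x$ on its boundary $c$. Put $R=X\setminus\operatorname{int}D$, and define two subgroups of $F_x$:
$$U=\widehat\pi_1(R,x),\qquad V=\widehat\pi_1(D\setminus\{t,y\},x).$$
Then $F_x$ is the profinite amalgam of $U$ and $V$ along $c$. Forgetting $y$ maps $U$ isomorphically onto $\widehat\pi_1(X,x)$.

Let $a_{xt},a_{xy},a_{yt}\in\Pi_2(X)$ be the standard pure braid generators in a slightly larger disc. The group $V$ is free on $a_{xt}$ and $a_{xy}$. The full twist $z\in a_{yt}V$ commutes with $V$.

**Lemma 4.1.** *The centralizer of $a_{yt}$ in $F_x$ is $U$.*

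*Proof.* The braid $a_{yt}$ is supported in the interior of $D$, so it commutes with $U$.

Conversely, let $w\in F_x$ commute with $a_{yt}$. After multiplying $w$ by an element of $U$, we may assume that $w\in F_y$. The element $a_{yt}$ is peripheral in $F_y$, so (S1) gives $w=a_{yt}^s$. Forgetting $x$ kills $w$ and sends $a_{yt}$ to a peripheral loop of $X$. Hence $s=0$. ∎

Call an automorphism of $\Pi_2(X)$ *normalized* if it preserves $F_x$ and $F_y$ and is the identity on $V$.

**Lemma 4.2.** *A normalized automorphism $\varphi$ preserves $U$.*

*Proof.* The elements $z$ and $a_{xt}$ agree modulo $F_y$, and $\varphi$ fixes $a_{xt}$. So $w=\varphi(z)z^{-1}$ lies in $F_y$. It also commutes with $V$.

Since $a_{xy}$ is peripheral in $F_y$, (S1) shows that $w$ is a power of $a_{xy}$. It commutes with $a_{xt}$ in the free group $V$, so $w=1$. Thus $\varphi$ fixes $z$, and therefore fixes $a_{yt}$. Now apply Lemma 4.1. ∎

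For the rest of this section, let $X=S_{g,1}$ with $g\ge1$. Let $R'$ be a compact surface of positive genus with one boundary component, and form the closed surface
$$\widetilde S=R\cup_cR'.$$
A normalized automorphism $\varphi$ restricts to an automorphism of $U$ fixing $c$. Extend it by the identity on the profinite fundamental groupoid of $R'$. By van Kampen's theorem, this gives an automorphism $\tilde\varphi$ of $\widehat\pi_1(\widetilde S)$, for any base point in $R'$. It commutes with all mapping classes supported in $R'$.

**Theorem 4.3.** *The class of $\tilde\varphi$ in $\operatorname{Out}(\widehat\pi_1(\widetilde S))$ normalizes $\check\Gamma(\widetilde S)$.*

*Proof.* Consider the subgroup
$$H=\{h\in\Gamma(\widetilde S):\ \tilde\varphi h\tilde\varphi^{-1}\in\check\Gamma(\widetilde S)\}.$$
It contains $\Gamma[R']$. It suffices to prove that $H=\Gamma(\widetilde S)$, because the same argument applies to $\varphi^{-1}$.

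*Step 1: $B_\alpha\subset H$ for every nonseparating curve $\alpha\subset R'$ and either choice of side.*

Choose a pair of pants $Y\subset R'$ that has $c$ and $\alpha$ as two of its boundary curves and lies on the chosen side of $\alpha$. Identify the interior of $R\cup Y$ with $X\setminus y$, by a map that is the identity on $R$ and makes $\alpha$ correspond to the puncture $y$. Then $\widehat\pi_1(R\cup Y)=F_x$.

Take one base point on each of the two boundary curves of $R\cup Y$. Let $\mathcal A$ be the group of automorphisms of the profinite fundamental groupoid on these base points that fix both base points and both boundary loops. There are continuous homomorphisms
$$\operatorname{Out}(F_x)\overset{q}{\longleftarrow}\mathcal A\overset{e}{\longrightarrow}\operatorname{Out}(\widehat\pi_1(\widetilde S)),$$
where $e$ extends by the identity on the rest of $\widetilde S$.

An element of $\ker q$ is given by conjugation by one loop at each base point. These loops commute with the boundary loops, so by (S1) they are powers of them. Thus $\ker q$ is topologically generated by the two boundary twists.

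Let $B$ be the group of mapping classes of $R\cup Y$, relative to the boundary, that induce pushes of $y$ on the interior. It contains both boundary twists. So the closure $\overline B$ of its image in $\mathcal A$ is the full preimage under $q$ of the image of $\Pi_2(X)$ in $\operatorname{Out}(F_x)$.

Extend $\varphi|_U$ by the identity on $Y$. This defines an element $\varphi_1\in\mathcal A$ with
$$q(\varphi_1)=\varphi|_{F_x},\qquad e(\varphi_1)=\tilde\varphi .$$
Since $\varphi$ is an automorphism of $\Pi_2(X)$, its restriction to $F_x$ normalizes the image of $\Pi_2(X)$ in $\operatorname{Out}(F_x)$. Hence $\varphi_1$ normalizes $\overline B$. As $e(\overline B)\subset\check\Gamma(\widetilde S)$, the group $H$ contains all pushes of $\alpha_+$ along loops in $R\cup Y$.

The group $H$ also contains $\tau_\alpha$ and all pushes of $\alpha_+$ along loops in $R'\setminus\alpha$, because these lie in $\Gamma[R']$. With $\alpha_+$ filled in, the two pieces $R\cup Y$ and $R'\setminus\alpha$ cover the cut surface and have connected intersection. By van Kampen's theorem, the two kinds of pushes and $\tau_\alpha$ generate $B_\alpha$. This proves Step 1.

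*Step 2: $H=\Gamma(\widetilde S)$.*

Let $\mathcal C$ be the set of nonseparating curves $\alpha\subset\widetilde S$ such that $B_\alpha\subset H$ for both choices of side. This set is $H$-invariant. By Step 1, it contains a pair of adjacent curves.

Suppose that $\alpha\in\mathcal C$ is adjacent to a curve in $\mathcal C$. By Lemma 2.1(3), every curve adjacent to $\alpha$ then lies in $\mathcal C$. Each such curve is again adjacent to a curve in $\mathcal C$, namely $\alpha$.

By (S3), $\mathcal C$ therefore contains every nonseparating curve. So $H$ contains every nonseparating twist, and $H=\Gamma(\widetilde S)$. ∎

## 5. Proof of Theorem B

### Removing the handles

Let $\Sigma=S_{h,m}$ with $3h-3+m>1$. Its *procongruence curve complex* and *procongruence pants graph* are the inverse limits of the quotients of the curve complex and the pants graph by congruence subgroups. Both carry an action of $P\check\Gamma(\Sigma)$ and contain their discrete counterparts. The vertices of the pants graph are the maximal simplices of the curve complex. We quote three results.

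**(P1)** Let $\nu$ be a multicurve, and let $G_\nu$ be the closure in $P\check\Gamma(\Sigma)$ of its discrete stabilizer. Every element of $P\check\Gamma(\Sigma)$ that commutes with the twists about the curves of $\nu$ lies in $G_\nu$. Every simplex containing $\nu$ is a $G_\nu$-translate of a discrete simplex containing $\nu$. See [B2, Theorem 4.5, Remark 4.7, Corollary 6.1] and [BF1, Theorem 4.10, Corollary 4.12].

**(P2)** Let $f$ be an automorphism of $P\check\Gamma(\Sigma)$ that preserves the set of conjugacy classes of procyclic groups generated by Dehn twists. Then $f$ acts simplicially on the procongruence curve complex, by the rule $f(\tau_\gamma^{\widehat{\mathbb Z}})=\tau_{f(\gamma)}^{\widehat{\mathbb Z}}$. See [B2, Theorem 6.9], [BF1, Proposition 7.2] and [BF2, Remark 1.3, Lemma 2.11].

**(P3)** If such an $f$ maps one edge of the procongruence pants graph to an edge, then $f$ is conjugation by an element of $\check\Gamma^\pm(\Sigma)$. This is the rigidity criterion [BF2, Theorem 2.17].

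**Proposition 5.1.** *Let $X=S_{g,1}$ with $g\ge1$, and let $\varphi$ be a normalized automorphism of $\Pi_2(X)$. Then the outer automorphism induced by $\varphi$ on $\widehat\pi_1(X,x)$ lies in $\check\Gamma(X)$.*

*Proof.* Take $R'$ of genus $g$, and mark a point $*$ in its interior. Put
$$\Sigma=\widetilde S\setminus\{*\}\cong S_{2g,1},\qquad G=P\check\Gamma(\Sigma),\qquad \pi=\widehat\pi_1(\widetilde S,*).$$
By (S2), $G$ is the preimage of $\check\Gamma(\widetilde S)$ in $\operatorname{Aut}(\pi)$. By Theorem 4.3, conjugation by $\tilde\varphi$ is an automorphism $f$ of $G$. It fixes every twist about a curve in $R'\setminus\{*\}$, including $\tau_c$.

*The automorphism $f$ satisfies the hypothesis of (P2).* It is enough to see that every topological type of curve in $\Sigma$ occurs in $R'\setminus\{*\}$. This is clear for nonseparating curves. A separating curve has a side of genus at most $g$. That side can be realized inside $R'$, with or without the point $*$ as required.

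*The automorphism $f$ maps an edge to an edge.* Let $\nu$ consist of $c$ and a pants decomposition of $R'\setminus\{*\}$. Obtain $\nu'$ from $\nu$ by an elementary move at a curve other than $c$. Let $\mu$ be a pants decomposition of $R$.

Since $f$ fixes all curves of $\nu$, the simplex $f(\mu\cup\nu)=f(\mu)\cup\nu$ contains $\nu$. The group generated by $\Gamma[R]$ and the twists about $\nu$ has finite index in the stabilizer of $\nu$. These twists fix every multicurve containing $\nu$. So (P1) gives
$$f(\mu)=u(\mu_1),$$
where $\mu_1$ is a discrete pants decomposition of $R$ and $u$ lies in the closure of $\Gamma[R]$ in $G$.

Both $f$ and $u$ fix all curves of $\nu$ and $\nu'$. Hence $f$ sends the edge $\{\mu\cup\nu,\ \mu\cup\nu'\}$ to the edge $u\{\mu_1\cup\nu,\ \mu_1\cup\nu'\}$.

*Conclusion.* By (P3), $f$ is conjugation by some $w\in\check\Gamma^\pm(\Sigma)$. Restricting to the normal subgroup $\pi\subset G$ shows that $w$ acts on $\pi$ as $\tilde\varphi$. Since $\tilde\varphi$ is the identity on $H_1(R',\widehat{\mathbb Z})$, the element $w$ does not reverse the intersection form. Therefore $\tilde\varphi=w\in G$.

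Now $\tilde\varphi$ commutes with the twists about $\nu$, so $\tilde\varphi\in G_\nu$ by (P1). The discrete stabilizer of $\nu$ preserves $R$, which is the only complementary component of positive genus. By (S1), $G_\nu$ acts on $U=\widehat\pi_1(R)$ through the closure of the mapping class group of $R$. In particular, $\varphi|_U$ lies in that closure.

Finally, forgetting $y$ identifies $U$ with $\widehat\pi_1(X,x)$, compatibly with $\varphi$ and with the mapping class groups. ∎

### The tripod homomorphism

For $n\ge4$ we use the following results of Hoshi and Mochizuki ([HM1, Theorem B], [HM2, Theorems A, C and 2.3]).

**(H1)** Every element of $\operatorname{Out}^F(\Pi_n)$ commutes with $\Sigma_n$. It permutes the conjugacy classes of peripheral subgroups in each kernel $\ker(\Pi_m\to\Pi_{m-1})$, for $m\le n$. The map $\operatorname{Out}^F(\Pi_n)\to\operatorname{Out}(\Pi_1)$ is injective. If $(g,r)\neq(0,3),(1,1)$, then $\operatorname{Out}(\Pi_n)=\operatorname{Out}^F(\Pi_n)\times\Sigma_n$.

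**(H2)** Let $V_0\subset\Pi_3$ be the free profinite group of rank two given by the third point moving in a disc around the other two. Every $\varphi\in\operatorname{Out}^F(\Pi_n)$ preserves the conjugacy class of $V_0$ and induces a well-defined outer automorphism $T(\varphi)$ of $V_0$. The image of $T$ is $\widehat{GT}\subset\operatorname{Out}(V_0)$. If $\varphi$ fixes a puncture $t$, then it also preserves the conjugacy class of the group $V\subset\Pi_2$ of §4, and it induces the same outer automorphism there.

By (H1), the outer action of $\widehat\Gamma(S)$ on $\Pi_n$ factors through an embedding of $\check\Gamma(S)$. Mapping classes can be chosen to fix a disc pointwise, so $\check\Gamma(S)\subset\ker T$.

Conversely, let $\varphi\in\ker T$. After composing with a mapping class, we may assume that $\varphi$ fixes every puncture. By (H1), it suffices to show that $\varphi$ acts on $\Pi_1=\widehat\pi_1(S)$ by an element of $\check\Gamma(S)$.

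**Case $r=1$.** By (H2), the outer automorphism induced on $\Pi_2(S)$ has a normalized representative. Apply Proposition 5.1.

**Case $r=0$.** Call the three points of $\Pi_3(S)$ $t,y,x$. Choose a representative of $\varphi$ on $\Pi_3(S)$ that is the identity on $V_0$. It preserves the kernel of forgetting $x$ and $y$, which is $\Pi_2(S\setminus t)$. Its restriction to this kernel is normalized.

By Proposition 5.1, it acts on $\widehat\pi_1(S\setminus t,x)$ by an element of $\check\Gamma(S\setminus t)$. So it acts on the quotient $\widehat\pi_1(S,x)$ by an element of $\check\Gamma(S)$.

**Case $r\ge2$.** We use induction on $r$. Let $S'$ be obtained from $S$ by filling in a puncture $t$. The kernel of $\Pi_n(S)\to\Pi_n(S')$ is normally generated by the loops of the strands around $t$, so (H1) shows that $\varphi$ preserves it.

The induced element of $\operatorname{Out}^F(\Pi_n(S'))$ lies in $\ker T$. By induction it lies in $P\check\Gamma(S')$. After composing $\varphi$ with an element of $P\check\Gamma(S)$, we may assume that this induced element is trivial.

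Use the notation of §4 with $X=S$. By (H1), we can choose a representative of $\varphi$ on $\Pi_2(S)$ that preserves $a_{yt}^{\widehat{\mathbb Z}}$. It then preserves $U$, by Lemma 4.1. Forgetting $y$ and filling in $t$ give $\varphi$-equivariant isomorphisms
$$\widehat\pi_1(S,x)\ \longleftarrow\ U\ \longrightarrow\ \widehat\pi_1(S'\setminus y,\,x).$$
The resulting identification of the two outer groups is induced by an orientation-preserving homeomorphism $S\cong S'\setminus y$.

On the right-hand group, $\varphi$ acts as conjugation by an element of $\Pi_2(S')$. This is a profinite point push, so it lies in $\check\Gamma(S'\setminus y)$. Hence $\varphi$ acts on the left-hand group by an element of $\check\Gamma(S)$.

This proves exactness. The last sentence of Theorem B follows from the product decomposition in (H1). ∎

## 6. Proof of Corollary 2

**Part 1.** Put $G=P\check\Gamma(S_{g,n})$. The group $\Pi_n$ has trivial centre, and $G/\Pi_n=\check\Gamma_g$ acts faithfully on it by outer automorphisms. So conjugation identifies $G$ with the preimage of $\check\Gamma_g$ in $\operatorname{Aut}(\Pi_n)$.

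It follows that restriction identifies the automorphisms of $G$ preserving $\Pi_n$ with the normalizer of $G$ in $\operatorname{Aut}(\Pi_n)$. By Theorem B, this normalizer is all of $\operatorname{Aut}(\Pi_n)$, and
$$\operatorname{Aut}(\Pi_n)/G\cong\widehat{GT}\times\Sigma_n .$$

**Part 2.** A reflection acts on $V_0$ as complex conjugation $\iota\in\widehat{GT}$. So $P\check\Gamma^\pm(S_{g,n})$ is the preimage of $\langle\iota\rangle\times\{1\}$ in $\operatorname{Aut}(\Pi_n)$.

The centralizer of $\iota$ in $\widehat{GT}$ is $\langle\iota\rangle$ [LS, Proposition 4]. The normalizer of $P\check\Gamma^\pm(S_{g,n})$ is therefore the preimage of $\langle\iota\rangle\times\Sigma_n$. This preimage is $\check\Gamma^\pm(S_{g,n})$.

**Part 3.** In genus 2 the profinite and procongruence completions agree [B1]. By part 1, we must show that $\Pi_n$ is characteristic in $G$. It suffices to show that every surjection $\Psi:G\to\widehat\Gamma_2$ kills $\Pi_n$.

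Recall that the quotient of $\Gamma_2$ by the hyperelliptic involution is $\Gamma(S_{0,6})$. Let $\psi:G\to\Sigma_6$ be the composite of $\Psi$ with the action on the six branch points.

We first identify $\psi$. The group $P\Gamma(S_{2,n})$ is generated by the twists $t_1,\dots,t_4$ about a chain of four curves, together with twists $t_5^{(j)}$ about curves that each extend it to a chain of five [FM, §4.4]. Each chain of five gives a homomorphism to $\Sigma_6$ from the braid group on six strands.

If one of these had cyclic image, the braid relations would force all the generators to have the same image under $\psi$. This contradicts surjectivity. A homomorphism from this braid group to $\Sigma_6$ with noncyclic image is the standard one, up to an automorphism of $\Sigma_6$ [Ko]. So, up to such an automorphism, $\psi(t_i)=(i\ \ i{+}1)$ for $i\le4$.

Each $\psi(t_5^{(j)})$ is then a transposition commuting with $(12)$, $(23)$ and $(34)$, so it equals $(56)$. Thus $L=\ker\psi$ is the kernel of the standard action on the branch points. In particular, $L$ contains $\Pi_n$ and a lift of the hyperelliptic involution.

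Now $\Psi$ induces a surjection $L\to\widehat{P\Gamma}(S_{0,6})$. Let $N$ be the image of $\Pi_n$. It is a topologically finitely generated closed normal subgroup.

The abelianization of $\Pi_n$ is $H_1(S_{2,0},\widehat{\mathbb Z})^n$, and the lifted involution acts on it by $-1$. The abelianization of $\widehat{P\Gamma}(S_{0,6})$ is torsion free. Hence $N$ lies in the commutator subgroup.

We show by induction that $N$ has trivial image in $\widehat{P\Gamma}(S_{0,k})$ for $3\le k\le6$. This is clear for $k=3$. If it holds for $k$, then the image of $N$ in $\widehat{P\Gamma}(S_{0,k+1})$ is a finitely generated closed normal subgroup of the free profinite group $\widehat\pi_1(S_{0,k})$. Such a subgroup is trivial or open [RZ, §8.6]. It is not open, because $\widehat\pi_1(S_{0,k})$ has infinite image in the abelianization of $\widehat{P\Gamma}(S_{0,k+1})$. So it is trivial.

Thus $N=1$, and $\Psi(\Pi_n)$ is central in $\widehat\Gamma_2$. It is then a quotient of the $G$-coinvariants of $H_1(S_{2,0},\widehat{\mathbb Z})^n$, which vanish. Hence $\Psi(\Pi_n)=1$. ∎

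## References

[As] M. Asada, *The faithfulness of the monodromy representations associated with certain families of algebraic curves*, J. Pure Appl. Algebra 159 (2001).

[B1] M. Boggi, *The congruence subgroup property for the hyperelliptic modular group: the open surface case*, Hiroshima Math. J. 39 (2009).

[B2] M. Boggi, *On the procongruence completion of the Teichmüller modular group*, Trans. Amer. Math. Soc. 366 (2014).

[B3] M. Boggi, *Automorphisms of profinite mapping class groups*, arXiv:2011.15075.

[BF1] M. Boggi, L. Funar, *Automorphisms of procongruence curve and pants complexes*, J. Topol. 16 (2023).

[BF2] M. Boggi, L. Funar, *Automorphisms of the procongruence pants complex*, arXiv:2311.17025.

[DDH] S. Diaz, R. Donagi, D. Harbater, *Every curve is a Hurwitz space*, Duke Math. J. 59 (1989).

[DGS] R. Detcherry, P. Godfard, R. Santharoubane, *On the density and surjectivity of SO(3)-Witten–Reshetikhin–Turaev quantum representations*, arXiv:2607.09633.

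[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[HM1] Y. Hoshi, S. Mochizuki, *On the combinatorial anabelian geometry of nodally nondegenerate outer representations*, Hiroshima Math. J. 41 (2011).

[HM2] Y. Hoshi, S. Mochizuki, *Topics Surrounding the Combinatorial Anabelian Geometry of Hyperbolic Curves II*, Lecture Notes in Math. 2299, Springer, 2022.

[HMM] Y. Hoshi, A. Minamide, S. Mochizuki, *Group-theoreticity of numerical invariants and distinguished subgroups of configuration space groups*, Kodai Math. J. 45 (2022).

[HS] D. Harbater, L. Schneps, *Fundamental groups of moduli and the Grothendieck–Teichmüller group*, Trans. Amer. Math. Soc. 352 (2000).

[Kl] A. Klukowski, *Congruence subgroup property for nilpotent groups and subsurface subgroups of mapping class groups*, preprint, 2024.

[Ko] S. Kolay, *Smallest noncyclic quotients of braid and mapping class groups*, Geom. Topol. 27 (2023).

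[LNS] P. Lochak, H. Nakamura, L. Schneps, *The Grothendieck–Teichmüller group $\widehat{GT}$ acts on the genus $g$ mapping class group with 0 or 1 marked point*, arXiv:2602.12462.

[Lo] P. Lochak, *Automorphisms of profinite and procongruence curve complexes and the Grothendieck–Teichmüller group*, Algebra i Analiz 37 (2025), no. 2.

[LS] P. Lochak, L. Schneps, *A cohomological interpretation of the Grothendieck–Teichmüller group*, Invent. Math. 127 (1997).

[MN] A. Minamide, H. Nakamura, *The automorphism groups of the profinite braid groups*, Amer. J. Math. 144 (2022).

[Mo] S. Mochizuki, *A combinatorial version of the Grothendieck conjecture*, Tohoku Math. J. 59 (2007).

[PW] A. Putman, B. Wieland, *Abelian quotients of subgroups of the mapping class group and higher Prym representations*, J. London Math. Soc. 88 (2013).

[RZ] L. Ribes, P. Zalesskii, *Profinite Groups*, 2nd ed., Springer, 2010.

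[Wi] H. Wilton, *The congruence subgroup property for mapping class groups and the residual finiteness of hyperbolic groups*, preprint, 2024.
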